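\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\sO}{\mathcal O}
\newcommand{\sV}{\mathcal V}
\newcommand{\sH}{\mathcal H}
\newcommand{\sK}{\mathcal K}
\newcommand{\sR}{\mathcal R}
\newcommand{\HH}{\mathbb H}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Irregular Connections in Any Dimension]{Gau\ss-Manin Determinants and Riemann-Roch for Irregular Connections in Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

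\begin{abstract}
The determinant of the Gau\ss-Manin connection is computed for an arbitrary integrable connection on a smooth quasi-projective variety of arbitrary dimension over a function field. No admissibility is assumed, and the $2$-torsion is determined. The terms at infinity are residues along finitely many formal curves. The same formula gives all higher algebraic Chern-Simons classes, and extends the Riemann-Roch theorem of Bloch and Esnault for flat bundles to irregular singularities.
\end{abstract}
\maketitle

\begin{quote}
Persons attempting to find a motive in this narrative will be prosecuted.\\[1ex]
Adventures of Huckleberry Finn\\
Mark Twain
\end{quote}

\section{Introduction}

Integrals of solutions of a linear differential equation with parameters satisfy a new differential equation in the parameters. The new equation is usually hard to write down, but one expects its Wronskian to be given by local data. In algebraic terms, let $K$ be a function field over a field $k$ of characteristic $0$, let $U/K$ be smooth of dimension $n$, and let $E$ be a vector bundle on $U$ with an integrable connection relative to $k$. The de Rham cohomology relative to $K$ carries the Gau\ss-Manin connection, and the problem is to compute
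\begin{equation}\label{det}
\det H^*_{DR}(U,E)\in\Omega^1_{K/k}/d\log K^\times .
\end{equation}
This is the first of the algebraic Chern-Simons classes $w_p$, $p\ge1$, and the Riemann-Roch problem asks for all of them.

For regular singularities the problem was solved in every dimension by Bloch and Esnault \cite{RR}, following work of T.~Saito and Terasoma on periods \cite{ST}. For irregular singularities, the known formulas concern $n=p=1$. Bloch and Esnault treated rank $1$ in \cite{BE1}. In \cite{BE} they conjectured a formula, modulo torsion, for the connections which they call admissible, and verified it for Fourier transforms and, after a double covering, for the rank $2$ Kloosterman connection. They proved it on $\mathbb P^1$ in \cite{BE2}. Beilinson, Bloch and Esnault \cite{BBE} then settled the determinant on all curves by a theory of local $\varepsilon$-factors, and asked for a generalization to higher dimension (\cite{BBE}, 1.7(c)). Patel \cite{Pa} and Groechenig \cite{Gr} have since constructed $\varepsilon$-lines in any dimension, and Groechenig equips them with a connection in the direction of the auxiliary $1$-forms. To our knowledge, no formula for \eqref{det} has resulted when $n>1$. In the $\ell$-adic setting there is a product formula in any dimension, up to roots of unity, due to Takeuchi \cite{Ta}.

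Here we solve the problem for all $n$, all $p$ and all $E$. The answer (theorem \ref{main}) has the shape
\begin{equation}\label{shape}
(-1)^nw_p(H^*_{DR}(U,E))=w_p(E)|_{Z(\nu)}-\sum_y\res\big(d\log g_y\wedge w_p(E_y)\big)+\tau .
\end{equation}
In it $\nu$ is a general closed logarithmic $1$-form, $Z(\nu)$ is its zero-cycle, and $\tau$ is an explicit $2$-torsion class, present only for $p=1$. Along the divisor at infinity, $E$ splits formally into pieces with exponential factors $e^\phi$. The condition $d\phi=g\nu$ defines finitely many formal curves, indexed by $y$, together with functions $g_y$ on them, and $E_y$ is the corresponding piece of $E$ restricted to the curve. Thus the sum in \eqref{shape} replaces the term $\res\Tr(dg\,g^{-1}A)$ of \cite{BE}. Suitable forms $\nu$ always exist once $U$ is stratified by general hypersurface sections (proposition \ref{exist}). For $n=p=1$ the result is in substance that of \cite{BBE}, with a different proof. For $p\ge2$ we eliminate $\nu$ and obtain a formula in Chern classes (theorem \ref{chern}), which seems to be new even for curves.

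The proof deforms $\nabla$ to $\nabla+s\nu$. The Gau\ss-Manin matrix of the deformed connection can be made polynomial in $s$, so its invariants at $s=0$ are the constant terms of its invariants at $s=\infty$, where stationary phase applies. Computing a determinant of cohomology by such a deformation is Laumon's idea \cite{La}. The Mellin transform was used for determinants of integrals by Loeser and Sabbah \cite{LS}, and formal stationary phase for it in one variable is in \cite{GL}. We rely on the resolution of turning points of Kedlaya and Mochizuki. The logarithmic characteristic variety in section 3 is the one used by Xiao \cite{X} to compute the Euler characteristic, and the comparison statement there is close to results of \cite{ES} and \cite{WZ}.

We do not treat periods, for which see \cite{Be} in the case of curves. We also do not know an integrable connection with $w_p\ne0$ for some $p\ge2$.

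\section{The Formula}

The field $k$ is algebraically closed of characteristic $0$, and $K/k$ is finitely generated. Connections are integrable and absolute, i.e. relative to $k$. The word relative refers to $K$.

We use three kinds of fields $F$ with a de Rham complex $\Omega^*_F$: finitely generated extensions of $k$; fields $L=\kappa((t))$ with $\kappa/K$ finite, with continuous forms; and finite extensions $L$ of $K((\hbar))$, with continuous forms modulo $d\hbar$, so that $\Omega^i_L=L\otimes_K\Omega^i_K$. For a connection $V$ over $F$ with matrix $A$, put
\begin{equation}
w_p(V)=\Tr(A^{2p-1})\in
\begin{cases}\Omega^1_F/d\log F^\times & p=1\\
\Omega^{2p-1}_F/d\Omega^{2p-2}_F & p\ge2.\end{cases}
\end{equation}
So $w_1(V)$ is the class of $\det V$. For $p\ge2$, $w_p$ is a nonzero rational multiple of the Newton class of \cite{RR}. We write $\delta_p=1$ if $p=1$, and $\delta_p=0$ otherwise.

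\begin{lem}\label{classes}
The class $w_p(V)$ is independent of the basis and additive in exact sequences. Let $r=\rk V$.
\begin{enumerate}
\item[(i)] Adding a closed scalar form $\alpha$ to the connection adds $\delta_pr\alpha$ to $w_p$.
\item[(ii)] If $F$ is finite over $F_0$, the class of $V$ regarded as a connection over $F_0$ is $\Tr_{F/F_0}w_p(V)+\delta_p\frac r2\,d\log\disc(F/F_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
A change of basis $g$ adds $d\log\det g$ to $\Tr A$. Let $p\ge2$. If two integrable connections differ by $B$, their Chern-Simons transgression form for the polynomial $\Tr(X^p)$ is a fixed nonzero multiple of $\Tr(B^{2p-1})$. Transgression forms add modulo exact forms, so a change of basis adds $\Tr(g^{-1}dg)^{2p-1}$ and an exact form. The first of these vanishes for triangular $g$, and triangular matrices generate $GL_r(F)$. Additivity is clear.

For (i), note that $(A+\alpha)^2=A^2$, and that positive even powers of a matrix of $1$-forms have trace $0$. For $p\ge2$, (ii) can be checked over a Galois closure, because the trace splits the pullback map, and there it is additivity. For $p=1$, compute in a product basis. One gets $\Tr_{F/F_0}\Tr A$ plus $r$ times the trace of the matrix of $(F,d)$ over $F_0$. The latter trace is $\frac12d\log\disc(F/F_0)$, since the trace form is horizontal.
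\end{proof}

For a connection $E$ on a smooth $K$-variety and a zero-cycle $\sum n_xx$ we put
$$\langle w_p(E),\textstyle\sum n_xx\rangle=\sum n_x\Tr_{K(x)/K}w_p(E|_x).$$
For $L=\kappa((t))$, the ordinary residue followed by $\Tr_{\kappa/K}$ gives
$$\res:\Omega^{i+1}_L\to\Omega^1_{L/K}\otimes_K\Omega^i_K\to\Omega^i_K,\qquad \tfrac{dt}t\wedge\alpha\mapsto\Tr_{\kappa/K}\alpha\quad(\alpha\in\Omega^i_\kappa).$$
This map is compatible with traces and anticommutes with $d$, and $\res(d\log g\wedge d\log f)$ is $d\log$ of the norm of a tame symbol. Hence $\res(d\log g\wedge w_p(V))$ is a well defined class over $K$, for $g\in L^\times$ and $V$ a connection over $L$.

Now let $X/K$ be smooth and projective of pure dimension $n$, let $D=\sum D_i$ be a divisor with strict normal crossings, and let $j:U=X-D\hookrightarrow X$. Put $\Omega=\Omega^1_{X/K}(\log D)$ and $\Omega^i=\bigwedge^i\Omega$. Let $(E,\nabla)$ be a connection of rank $r$ on $U$.

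At a closed point $x\in D$, take coordinates $z_1,\dots,z_n$ in which $D$ is defined by $z=z_1\cdots z_l$. Consider the extensions $\sO'=K'[[t_1,\dots,t_n]]$ of $\hat\sO_x$, where $K'/K(x)$ is finite, $t_i^e=z_i$ for $i\le l$, and $t_i=z_i$ for $i>l$.

\begin{defn}\label{good}
$E$ is \emph{good} on $(X,D)$ if for every closed point $x\in D$ there is such an $\sO'$ and a decomposition
\begin{equation}\label{local}
j_*E\otimes\sO'=\bigoplus_\alpha\big(\Lambda_\alpha[1/z],\nabla_\alpha+d\phi_\alpha\big)
\end{equation}
of the following kind. Each $\Lambda_\alpha$ is a free $\sO'$-module with a logarithmic connection $\nabla_\alpha$. Either $\phi_\alpha=0$, in which case we put $\mu_\alpha=1$, or $\mu_\alpha\phi_\alpha$ is a unit for some monomial $\mu_\alpha\ne1$ in $t_1,\dots,t_l$.
\end{defn}

If $\phi_\alpha\neq0$, the value of $\mu_\alpha d\phi_\alpha$ in $\Omega\otimes K'$ has nonzero residue along some $D_i$. We call the lines spanned by these vectors the \emph{polar lines} at $x$. They do not depend on the choices, by proposition \ref{lattice}(i) below. Goodness is preserved by pullback along maps of normal crossings pairs.

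By the theorem of Kedlaya (\cite{K2}, theorem 8.1.3, and \cite{K3}) and Mochizuki \cite{Mo}, every connection becomes good after blowing up $X$ over $D$. So every connection on a smooth quasi-projective $U$ is good on some compactification.

\begin{remark}
It suffices to quote this theorem for the relative connection. Take the $\phi_\alpha$ distinct modulo $\sO'$. Take bases in which the relative matrix of $\nabla_\alpha$ is $\sum_{i\le l}C_i\,dt_i/t_i$, where $C_i$ has entries in $K'$ and no two eigenvalues of $C_i$ differ by a nonzero integer. Integrability then forces the matrix of a derivation $\xi$ of $K'/k$ to be block diagonal, each block being the sum of $\xi(\phi_\alpha)$ and a matrix with entries in $K'$.
\end{remark}

The formula involves only the generic structure of $E$ along $D$. We use the Levelt-Turrittin theorem with parameters (\cite{Ma}; \cite{An}, \S3; for absolute connections see also \cite{BBE}, 5.10) in the following form. There is a dense affine open $D^\circ=\Spec R$ in the smooth locus of $D$, whose formal neighborhood has ring $R[[z]]$, such that
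\begin{equation}\label{LT}
j_*E\otimes R[[z]]=\Lambda_0[1/z]\oplus\bigoplus_a\big(\Lambda_a[1/t],\nabla_a+d\phi_a\big).
\end{equation}
Here $Y_a^\circ=\Spec R_a$ is connected and finite \'etale over $D^\circ$, and $R_a[[t]]$ is an $R[[z]]$-algebra in which $z$ is a unit times a power of $t$. The modules $\Lambda_0$ and $\Lambda_a$ are locally free of finite rank over $R[[z]]$ and $R_a[[t]]$ respectively, and have logarithmic connections. Finally $\phi_a\in t^{-m_a}R_a[[t]]^\times$ with $m_a\ge1$. (The theorem is usually stated over a Galois covering of $R((z))$. There is one index $a$ for each orbit of nonzero polar parts $\phi$, and $R_a((t))$ is the ring fixed by the stabilizer.) We fix such a decomposition and put $r_a=\rk\Lambda_a$.

Let $\pi_a:Y_a^\circ\to X$ be the projection. The form $t^{m_a}d\phi_a$ spans a line subbundle $\ell_a\subset\pi_a^*\Omega$, and the polar lines over $D^\circ$ are the fibres of the $\ell_a$. The quotient
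$$Q_a=\pi_a^*\Omega/\ell_a$$
has rank $n-1=\dim Y_a^\circ$.

\begin{defn}\label{transverse}
A closed form $\nu\in\Gamma(X,\Omega^1_{X/k}(\log D))$ is \emph{transverse} if
\begin{enumerate}
\item[(a)] its residues along the $D_i$, which lie in $k$, are nonzero, and the zero scheme $Z(\nu)\subset U$ of its image in $\Omega$ is finite and reduced;
\item[(b)] at no closed point of $D-D^\circ$ does $\nu$ lie on a polar line;
\item[(c)] for each $a$, the zero scheme $Z_a(\nu)\subset Y_a^\circ$ of its image in $Q_a$ is finite and reduced.
\end{enumerate}
\end{defn}

Let $\nu$ be transverse. For $x\in Z(\nu)$, write the relative form as $\sum\nu_idz_i$ in coordinates at $x$, and put
\begin{equation}
h_x=\det(\partial\nu_i/\partial z_{i'})(x),\qquad q_x=\disc(K(x)/K)\,N_{K(x)/K}(h_x).
\end{equation}

For $y\in Z_a(\nu)$, put $\kappa=K(y)$, $m=m_a$, $r_y=r_a$. Let $\hat\sO_y=\kappa[[t,v_2,\dots,v_n]]$ be the completion of $R_a[[t]]$ at $y$. As a relative form, $\nu=\rho\,dt/t+df$ with $\rho\in k^\times$ and $f(0)=0$. We replace $t$ by $t\exp(f/\rho)$, so that
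\begin{equation}\label{normal}
\nu=\rho\,dt/t\ \text{ relatively},\qquad\phi_a=t^{-m}b(t,v),\qquad b\in\hat\sO_y^\times .
\end{equation}
The image of $\nu$ in $Q_a$ is $\frac\rho{mb}\sum(\partial b/\partial v_i)dv_i$. So (c) says that $b(0,v)$ has a nondegenerate critical point at $v=0$. The equations $\partial b/\partial v_i=0$ therefore define a formal curve $\gamma_y$ with parameter $t$. Along $\gamma_y$ we have an equality of sections of $\Omega$,
\begin{equation}\label{g}
d\phi_a=g_y\,\nu,\qquad g_y=-m\rho^{-1}b(0)\,t^{-m}+\dots\in L_y:=\kappa((t)).
\end{equation}
Let $E_y$ be the connection over $L_y$ obtained by restricting $(\Lambda_a[1/t],\nabla_a+d\phi_a)$ to $\gamma_y$. Put
\begin{equation}
h_y=\det\Big(\frac{\partial^2b}{\partial v_i\partial v_{i'}}\Big)(0),\qquad q_y=\disc(\kappa/K)^m\,N_{\kappa/K}\big(b(0)^{mn-1}h_y^m\big).
\end{equation}
Empty determinants are $1$. We write $w_p(H^*_{DR})$ for $\sum(-1)^iw_p(H^i_{DR})$.

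\begin{thm}\label{main}
Let $E$ be good on $(X,D)$ and let $\nu$ be transverse. Then for all $p\ge1$,
\begin{multline}\label{formula}
(-1)^nw_p(H^*_{DR}(U,E))=\langle w_p(E),Z(\nu)\rangle-\sum_y\res\big(d\log g_y\wedge w_p(E_y)\big)\\
+\frac{\delta_p}2\,d\log\Big(\prod_xq_x^{\,r}\prod_yq_y^{\,r_y}\Big),
\end{multline}
where $x$ runs through $Z(\nu)$ and $y$ through $\coprod_aZ_a(\nu)$.
\end{thm}

For $p=1$ this is an equality in $\Omega^1_K/d\log K^\times$, with no torsion neglected. The proof occupies sections 3 and 4. We first show that the theorem computes the classes in all cases.

As in \cite{RR}, lemma 1.1, take a line bundle $\mathcal L$ such that $\mathcal L$ and all $\mathcal L(-D_i)$ are very ample. Choose general bases for their spaces of sections, and let $H_1,\dots,H_N$ be the divisors of the basis elements. Then $D+\sum H_i$ has strict normal crossings. For $I\subset\{1,\dots,N\}$ put
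$$X_I=\bigcap_{i\in I}H_i,\qquad D_I=\Big(D+\sum_{i\notin I}H_i\Big)\Big|_{X_I},\qquad U_I=X_I-D_I .$$

\begin{prop}\label{exist}
If $E$ is good on $(X,D)$, then it is good on each $(X_I,D_I)$, and it admits a transverse form $\nu_I$ there. Moreover
$$w_p(H^*_{DR}(U,E))=\sum_Iw_p(H^*_{DR}(U_I,E)).$$
\end{prop}

\begin{proof}
Goodness is preserved by pullback. The $U_I$ stratify $U$, and the equality follows from the Gysin sequences, which are horizontal and shift degrees by even numbers.

Regard the basis elements as sections of $\mathcal L$. Let $W$ be the $k$-span of the forms $d\log f$ on $X_I$, where $f$ is a ratio of two basis elements with indices outside $I$. At any point, the ratios from the basis of $\Gamma(\mathcal L)$ which are regular there have differentials generating $\Omega^1_{X_I/K}$. Also, each component of $D_I$ through the point has one of the ratios $f$ as a local equation. So $W$ generates $\Omega_I:=\Omega^1_{X_I/K}(\log D_I)$, and hence the quotients $Q_a$. By Bertini's theorem, (a) and (c) hold on a dense open subset of $W\otimes K$.

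By proposition \ref{lattice}(i), the polar lines over $D_I-D_I^\circ$ lie in a closed subset of the total space of $\Omega_I$ of dimension less than $\dim X_I=\rk\Omega_I$. A general section misses it, which gives (b). Finally, $W$ is Zariski dense in $W\otimes K$.
\end{proof}

\section{Lattices}

From now on $E$ is good. Let $\Theta\subset\tilde\Theta$ be the duals of $\Omega$ and of $\Omega^1_{X/k}(\log D)$. Let $\sV$ be the sheaf of rings of differential operators generated by $\sO_X$ and $\Theta$. It is filtered by order, with $\operatorname{gr}\sV=\operatorname{Sym}\Theta$. For a coherent $\sV$-module $M$, let $\Ch(M)$ be the support of $\operatorname{gr}M$, for any good filtration. It is a closed subset of the total space of $\Omega$. For $y\in Y_a^\circ$ we write $\Lambda_y$ for the completion of $\Lambda_a$ at $y$.

\begin{prop}\label{lattice}
There is a coherent $\sV$-submodule $M\subset j_*E$, stable under $\tilde\Theta$ and with $M|_U=E$, which has the following properties.
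\begin{enumerate}
\item[(i)] The geometric fibre of $\Ch(M)$ over a closed point of $X$ is the union of $0$ and the polar lines, if any.
\item[(ii)] The inclusion of relative de Rham complexes $M\otimes\Omega^*\to j_*E\otimes\Omega^*$ is a quasi-isomorphism.
\item[(iii)] For a closed point $x\in D^\circ$, the decomposition \eqref{LT} induces
$$M\otimes\hat\sO_x=M^0\oplus\bigoplus_{y\mapsto x}\Lambda_y[1/t],$$
with $M^0$ finitely generated over $\hat\sO_x$.
\end{enumerate}
\end{prop}

\begin{proof}
At a closed point of $D$, with the notation of \eqref{local}, let $\sV'=\sO'\otimes\sV$. This is a noetherian ring, and $z_i\sV'=\sV'z_i$ for $i\le l$. The module
$$N=\bigoplus N_\alpha,\qquad N_\alpha=\Lambda_\alpha[1/\mu_\alpha],$$
is stable under $\tilde\Theta$. Filter $N_\alpha$ by the $\mu_\alpha^{-c}\Lambda_\alpha$, $c\ge0$. Then
\begin{equation}\label{gr}
\operatorname{gr}N_\alpha=\Lambda_\alpha[T]/(\mu_\alpha T),\qquad\theta\in\Theta\text{ acting by }\mu_\alpha\theta(\phi_\alpha)T .
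\end{equation}
If $\phi_\alpha\neq0$, some $\mu_\alpha\theta(\phi_\alpha)$ is a unit. So the filtration is good, $N$ is finitely generated over $\sV'$, and the closed fibre of $\Ch(N)$ is as described in (i).

Let $M_0\subset j_*E$ be the $\sV$-module generated by a coherent extension of $E$, and put $M_{c+1}=M_c+\tilde\Theta M_c$. These are coherent $\sV$-modules, since $\tilde\Theta/\Theta$ is locally generated by lifts of derivations of $K$, and such lifts normalize $\sV$. Multiplying the $\Lambda_\alpha$ by a negative power of $z$, we may assume $\sO'\otimes M_0\subset N$. Then all $\sO'\otimes M_c$ lie in the noetherian module $N$. By faithful flatness the chain $M_c$ is stationary at each closed point. The supports of the $M_{c+1}/M_c$ are closed and decreasing, so the chain is stationary on $X$. Let $M$ be its union, and $M'=\sO'\otimes M$.

Both $M'$ and $N$ are finitely generated over $\sV'$, and they agree after inverting $z$. So $z^cN\subset M'\subset N$ for some $c$. As \eqref{gr} applies equally to $z^cN$, we get (i). The same argument over $\hat\sO_x$, with $N=(\Lambda_0\otimes\hat\sO_x)\oplus\bigoplus\Lambda_y[1/t]$, gives (iii), because $z$ is invertible on $\Lambda_y[1/t]$. Both arguments also apply to $M(cD)$. It remains to show that $M(cD)$ satisfies (ii) for large $c$.

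The operator $\theta_i=z_i\partial/\partial z_i$ induces a $\sV$-linear endomorphism of $M/M(-D_i)$ which is independent of the coordinates. We claim it is killed by a nonzero polynomial $\beta_i$ with coefficients in $k$. Supports of coherent $\sV$-modules are closed, so it suffices to prove this at each closed point of $D_i$.

If $t_i$ divides $\mu_\alpha$, then $z_iN_\alpha=N_\alpha$. If not, $\theta_i(\phi_\alpha)$ is divisible by $t_i$. Then $e\theta_i$ acts on $t_i^cN_\alpha/t_i^{c+1}N_\alpha$ as $c$ plus the residue of $\nabla_\alpha$, whose characteristic polynomial has coefficients in $k$ by integrability. So for every $c$ there is a polynomial $\beta\neq0$ with $\beta(\theta_i)N\subset z_i^cN$. The increasing chain of $\sV'$-modules $\{v\in N:z_i^cv\in M'\}$ is stationary, whence $M'\cap z_i^cN\subset z_iM'$ for large $c$. This proves the claim.

For $P=\sum c_iD_i$, it follows that $\beta_i(\theta_i+c_i)$ kills $M(P)/M(P-D_i)$. Hence $\theta_i$ is bijective on this quotient once $c_i$ is large. By Cartan's formula, $\theta_i$ is homotopic to zero on the logarithmic de Rham complex of the quotient, which is therefore acyclic. Since $j_*E=\varinjlim M(P)$, we obtain (ii) for $M(cD)$ with $c$ large.
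\end{proof}

\section{The Mellin Transform}

Fix $M$ as in proposition \ref{lattice} and a transverse form $\nu$. Let $s$ be a variable with $ds=0$, and put
$$\sH^i=\HH^i\big(X,(M[s]\otimes\Omega^*,\nabla+s\nu)\big).$$
Since $\nu$ is closed as an absolute form and $M$ is stable under $\tilde\Theta$, the absolute logarithmic de Rham complex of $(M[s],\nabla+s\nu)$ is defined. Its filtration by degree in $\Omega^*_K$ gives the $K[s]$-module $\sH^i$ an integrable Gau\ss-Manin connection $\sH^i\to\Omega^1_K\otimes_K\sH^i$.

Put $\hbar=1/s$. Choose a good filtration $F$ on $M$ with $F_{-1}=0$, and define
$$\sR=\bigoplus_cF_cM\,\hbar^c,\qquad\sK=(\sR\otimes\Omega^*,\hbar\nabla+\nu).$$
Rescaling the terms by powers of $\hbar$ identifies $\HH^i(X,\sK)[1/\hbar]$ with $\sH^i[1/s]$.

Let $\CT:K((\hbar))\otimes_K\Omega^*_K\to\Omega^*_K$ be the coefficient of $\hbar^0$. It commutes with $d$, and it sends $d\log f$ to $d\log$ of the leading coefficient of $f$. So it can be applied to the classes $w_p$.

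\begin{prop}\label{CT}
The modules $\sH^i$ and $\HH^i(X,\sK)$ are finitely generated over $K[s]$ and $K[\hbar]$ respectively, and
$$w_p(H^*_{DR}(U,E))=\sum_i(-1)^i\CT\,w_p\big(\sH^i\otimes_{K[s]}K((\hbar))\big).$$
\end{prop}

\begin{proof}
Consider the complex $\mathcal P=(\sR[\sigma]\otimes\Omega^*,\hbar\nabla+\sigma\nu)$. Give $\hbar$ and $\sigma$ weight $1$, and $\Omega^i$ weight $-i$. Then $\mathcal P$ is a complex of graded $K[\hbar,\sigma]$-modules with weights $\ge-n$, and $\sigma,\hbar$ is a regular sequence on its terms. The quotient $\mathcal P/(\sigma,\hbar)$ is the Koszul complex of $\operatorname{gr}M$. Its cohomology sheaves are coherent over $\operatorname{Sym}\Theta$ and killed by $\Theta$. They are thus coherent over $\sO_X$, and the hypercohomology is finite dimensional. We have injections
$$\HH^i(\mathcal P/\sigma)/\hbar\hookrightarrow\HH^i(\mathcal P/(\sigma,\hbar)),\qquad\HH^i(\mathcal P)/\sigma\hookrightarrow\HH^i(\mathcal P/\sigma).$$
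Two applications of the graded Nakayama lemma show that $\HH^i(\mathcal P)$ is finitely generated over $K[\hbar,\sigma]$. Setting $\hbar=1$, or $\sigma=1$, is exact on graded modules and gives $\sH^i$, or $\HH^i(X,\sK)$. This proves the first assertion.

By proposition \ref{lattice}(ii) there are horizontal exact sequences
$$0\to\sH^i/s\sH^i\to H^i_{DR}(U,E)\to\ker(s|\sH^{i+1})\to0 .$$
The torsion submodule of $\sH^i$ is a finite dimensional connection over $K$ on which $s$ acts horizontally, so the kernel and cokernel of $s$ on it have the same classes. Writing $\bar\sH^i$ for the free quotient of $\sH^i$, we get
$$w_p(H^*_{DR}(U,E))=\sum(-1)^iw_p(\bar\sH^i/s\bar\sH^i).$$
In a basis of $\bar\sH^i$ the connection matrix $A(s)$ is polynomial in $s$, and $\Tr A(0)^{2p-1}=\CT\Tr A(s)^{2p-1}$.
\end{proof}

In the rest of this section forms are taken modulo $d\hbar$, except under the sign $\res$. We need the algebraic form of the Gaussian integral. Let $O=\kappa[[\tau]]$ be the ring of integers of a finite extension of $K((\hbar))$, and let $S=O[[u_1,\dots,u_n]]$. Modulo $d\hbar$ we have $d\tau/\tau\in O\otimes_K\Omega^1_K$. By $1$-forms on $S$ we mean elements of $(S\otimes_K\Omega^1_K)\oplus\bigoplus S\,du_i$.

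\begin{lem}\label{gauss}
Let $P$ be a free $S$-module of finite rank with a connection $\nabla_P$. Let $\eta$ be a closed $1$-form on $S$, and let $\eta_i$ be the coefficient of $du_i$. Assume that the $\eta_i$ vanish at $u=0$, and that $\Delta=\det(\partial\eta_i/\partial u_{i'})|_{u=0}$ is a unit of $O$. Then the complex
$$C=(P\otimes\Omega^*_{S/O},\ \hbar\nabla_P+\eta)$$
has cohomology only in degree $n$. With the Gau\ss-Manin connection of $\nabla_P+\eta/\hbar$,
$$H^n(C)[1/\hbar]\cong\Big(P[1/\hbar]\big|_{u=0},\ \nabla_P+\eta/\hbar-\tfrac12\,d\log\Delta\Big).$$
\end{lem}

\begin{proof}
By the formal Poincar\'e lemma, $P$ is the pullback of the connection $P_0=P|_{u=0}$, and $\eta=\eta|_{u=0}+d\Phi$ with $\Phi\in(u)^2$. By the formal Morse lemma we may change the coordinates $u$ so that $\Phi=\frac12\sum c_iu_i^2$. Here $c_i\in O^\times$, and $\prod c_i$ is $\Delta$ times a square.

Now $C$ is the Koszul complex of the operators $\hbar\,\partial/\partial u_i+c_iu_i$ on $P_0[[u]]$. With $du=du_1\wedge\dots\wedge du_n$, the inclusion $P_0\,du[-n]\to C$ is a quasi-isomorphism modulo $\hbar$. Both complexes are $\hbar$-adically complete and torsion free, so it is a quasi-isomorphism. For $e\in P_0$, the Gau\ss-Manin connection sends $e\,du$ to the class of
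$$\Big(\nabla_Pe+\hbar^{-1}\eta|_{u=0}\,e+\frac1{2\hbar}\sum dc_i\,u_i^2e\Big)\otimes du .$$
Applying the $i$-th operator to $u_ie$ shows that $c_iu_i^2e\,du=-\hbar e\,du$ in $H^n(C)$. The lemma follows.
\end{proof}

For $x\in Z(\nu)$ put $L_x=K(x)((\hbar))$. For $y\in Z_a(\nu)$, make $L_y$ an extension of $K((\hbar))$ by
\begin{equation}\label{hbar}
\hbar=-1/g_y=\frac\rho{m\,b(0)}\,t^m+\dots
\end{equation}
Define connections over these fields by
\begin{align*}
G_x&=\big(E|_x\otimes L_x,\ \nabla+\hbar^{-1}\nu|_x-\tfrac12\,d\log h_x\big),\\
G_y&=\big(E_y,\ \nabla+\hbar^{-1}\nu|_{\gamma_y}-\tfrac12\,d\log(b(0)^{1-n}h_y)\big).
\end{align*}

\begin{thm}[Stationary phase]\label{phase}
The module $\sH^i$ is torsion for $i\ne n$. As connections over $K((\hbar))$,
$$\sH^n\otimes_{K[s]}K((\hbar))\cong\bigoplus_xG_x\oplus\bigoplus_yG_y .$$
\end{thm}

\begin{proof}
For a complex $C$ of $K[\hbar]$-modules put
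$$\hat H^i(C)=H^i\big(R\varprojlim_c\,C\otimes^LK[\hbar]/\hbar^c\big)[1/\hbar].$$
A map which is a quasi-isomorphism modulo $\hbar$ (in the derived sense) induces an isomorphism on $\hat H^*$. So does an injection whose cokernel is killed by a power of $\hbar$. For the complexes of lemma \ref{gauss}, $\hat H^i(C)=H^i(C)[1/\hbar]$. By the finiteness in proposition \ref{CT},
$$\hat H^i(R\Gamma(X,\sK))=\sH^i\otimes K((\hbar)).$$

We first localize. The complex $\sK/\hbar$ is the Koszul complex of $\operatorname{gr}M$ for the equations of the graph of $-\nu$. It is $\sO_X$-linear. Its cohomology sheaves are coherent, and are supported where $-\nu$ meets $\Ch(M)$. By proposition \ref{lattice}(i) and transversality, this is the finite set
$$\Sigma=Z(\nu)\cup\bigcup_a\pi_a(Z_a(\nu)).$$
Let $\sK_x$ be the complex with terms $\hat\sO_x\otimes\sR\otimes\Omega^i$. It follows that $R\Gamma(X,\sK)\to\bigoplus_{x\in\Sigma}\sK_x$ is a quasi-isomorphism modulo $\hbar$. Any two good filtrations on $M\otimes\hat\sO_x$ are contained in shifts of each other. So we may compute $\hat H^*(\sK_x)$ with whichever good filtration we like.

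For $x\in Z(\nu)$, take the filtration with a single jump, in degree $0$. Let $O=K(x)[[\hbar]]$, and map $\hat\sO_x[\hbar]$ to $S$ by $z_i\mapsto u_i$. This is an isomorphism modulo $\hbar$. Lemma \ref{gauss}, with $\eta=\nu$, gives the summand $G_x$.

For $x\in\Sigma\cap D$ use proposition \ref{lattice}(iii). Give $M^0$ the filtration with a single jump, and filter $\Lambda_y[1/t]$ by the $t^{-cm}\Lambda_y$. The characteristic variety of $M^0$ misses $-\nu(x)$, and so does that of $\Lambda_y[1/t]$ for $y\in Y_a^\circ-Z_a(\nu)$. The corresponding summands of $\sK_x$ are acyclic modulo $\hbar$.

Now let $y\in Z_a(\nu)$, with coordinates as in \eqref{normal}. Translating the $v_i$ by power series in $t$, we may assume that $\gamma_y$ is the curve $v=0$. The Rees module of $\Lambda_y[1/t]$ is
$$\bigoplus_{c\ge0}t^{-cm}\Lambda_y\hbar^c=\Lambda_y[T],\qquad\hbar=t^mT .$$
So the summand of $\sK_x$ belonging to $y$ is
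$$\sK_y=\Big(\Lambda_y[T]\otimes\Omega^*,\ \hbar\nabla_a+f_1\frac{dt}t+\sum_{i\ge2}f_i\,dv_i\Big),$$
where
$$f_1=T\Big(t\frac{\partial b}{\partial t}-mb\Big)+\rho,\qquad f_i=T\frac{\partial b}{\partial v_i}\quad(i\ge2).$$
Let $O=\kappa[[\tau]]$ be the ring of $\gamma_y$, with $\tau=t|_{\gamma_y}$ and with $\hbar\in O$ given by \eqref{hbar}. Define a homomorphism of $K[\hbar]$-algebras $\iota:\hat\sO_y[T]\to S$ by
$$t\mapsto\tau\exp(u_1),\qquad v_i\mapsto u_i,\qquad T\mapsto\hbar\tau^{-m}\exp(-mu_1).$$
Put $P=\iota^*\Lambda_y$ and $\eta=\iota^*(\hbar\,d\phi_a+\nu)$. Since $\iota^*(dt/t)=du_1+d\tau/\tau$ and $\hbar\tau^{-m}$ is a unit, neither $\nabla_P=\iota^*\nabla_a$ nor $\eta$ has poles. We have $\eta_i=\iota(f_i)$, and these vanish at $u=0$ by \eqref{g} and \eqref{hbar}.

Let $T_0=\rho/(m\,b(0))$. Modulo $\tau$, the matrix $(\partial\eta_i/\partial u_{i'})|_{u=0}$ is $T_0$ times a block diagonal matrix, whose blocks are $m^2b(0)$ and the Hessian of $b(0,v)$. Hence
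$$\Delta\equiv T_0^n\,m^2\,b(0)\,h_y\pmod\tau ,$$
and $\Delta$ is $b(0)^{1-n}h_y$ times the square of a unit. Thus lemma \ref{gauss} applies. Its complex $C$ has $H^n(C)[1/\hbar]\cong G_y$.

We claim that $\iota^*:\sK_y\to C$ is a quasi-isomorphism modulo $\hbar$. Modulo $\hbar$, the two complexes are the Koszul complexes of $(f_i)$ and of $(\eta_i)$. The equation $f_1=0$ expresses $T$ as a unit of $\hat\sO_y$, and the remaining equations then say $v=0$. So $\iota$ induces an isomorphism
$$\hat\sO_y[T]/(f_1,\dots,f_n)\cong S/(\eta_1,\dots,\eta_n)=O .$$
In particular $\hbar,f_1,\dots,f_n$ have a single common zero, at which the local ring is regular of dimension $n+1$. They form a regular sequence there. The same holds for $\hbar,\eta_1,\dots,\eta_n$ in $S$. So both Koszul complexes have cohomology only in degree $n$, where $\iota^*$ is the identity of $\Lambda_y\otimes O/\hbar$. This proves the claim.

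We have obtained the required isomorphism of $K((\hbar))$-vector spaces, and the vanishing for $i\neq n$. On $\sH^n$ the isomorphism is given, up to a power of $\hbar$, by projecting to horizontal summands and pulling back forms to the rings $S[1/\hbar]$. These operations are defined on the absolute de Rham complexes of $\nabla+\nu/\hbar$, and they respect the filtration by degree in $\Omega^*_K$. The isomorphism is therefore horizontal.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
By proposition \ref{CT} and theorem \ref{phase}, the left side of \eqref{formula} is the sum of the constant terms of the classes of the $G_x$ and $G_y$, regarded as connections over $K((\hbar))$. We compute these with lemma \ref{classes}. Note that the class of $\frac12d\log q$ depends on $q$ only modulo squares.

The form $\hbar^{-1}\nu|_x$ has no constant term. So $G_x$ contributes
$$\Tr_{K(x)/K}w_p(E|_x)+\delta_p\tfrac r2\,d\log q_x .$$

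For a form $\omega$ on $L_y$, compatibility of residues with traces gives
$$\CT\Tr_{L_y/K((\hbar))}(\omega\bmod d\hbar)=\res(d\log\hbar\wedge\omega)=-\res(d\log g_y\wedge\omega).$$
Taking $\omega=w_p(E_y)$ yields the residue term in \eqref{formula}. This finishes the case $p\ge2$.

For $p=1$ there are three more terms, each multiplied by $r_y$. The first comes from $\omega=\nu/\hbar=-g_y\nu$. It equals
$$\res(dg_y\wedge\nu)=\res d(g_y\nu)=-d\res(g_y\nu)=-d\res(d\phi_a)=0,$$
because the residue of a $1$-form depends only on its relative part. The second is
$$-\tfrac m2\,d\log N_{\kappa/K}\big(b(0)^{1-n}h_y\big).$$
The third is $\frac12\CT d\log\disc(L_y/K((\hbar)))$. By \eqref{hbar}, $L_y$ is obtained from $\kappa((\hbar))$ by adjoining an $m$-th root of $b(0)\hbar$. So the discriminant is
$$\disc(\kappa/K)^m\,N_{\kappa/K}\big(b(0)\hbar\big)^{m-1}$$
up to squares. Since $m(n-1)+m-1=mn-1$, the second and third terms add up to $\frac12d\log q_y$.
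\end{proof}

\section{Chern Classes}

We now remove $\nu$ and the stratification from the formula when $p\ge2$. The two lemmas are a form of Esnault's observation (\cite{Es}, theorem 2.4) that the higher classes are unramified.

\begin{lem}\label{tame}
Let $p\ge2$. Let $\Lambda$ be a free $\kappa[[t]]$-module with a logarithmic connection $\nabla$, and let $V=(\Lambda[1/t],\nabla+d\phi)$. Let $\Psi$ be the connection on $\Lambda/t\Lambda$ obtained from $\nabla$ by putting $t=0$ and $dt/t=0$. Then for $g\in\kappa((t))^\times$,
$$\res(d\log g\wedge w_p(V))=\operatorname{ord}(g)\Tr_{\kappa/K}w_p(\Psi).$$
\end{lem}

\begin{proof}
By lemma \ref{classes}(i) we may take $\phi=0$. Write $A=C\,dt/t+B$, where $B$ does not involve $dt$. Then
$$\Tr A^{2p-1}=\Tr B^{2p-1}+(2p-1)\frac{dt}t\wedge\Tr(CB^{2p-2}).$$
It suffices to find a basis in which $\Tr(CB^{2p-2})$ vanishes at $t=0$. Now $C(0)$ is a horizontal endomorphism of $\Psi$, with eigenvalues in $k$. So in a suitable basis $B(0)$ and $C(0)$ are block triangular, and the diagonal blocks of $C(0)$ are scalar. The trace is then a linear combination of traces of positive even powers of matrices of $1$-forms, and it vanishes.
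\end{proof}

\begin{lem}\label{chow}
Let $Y/K$ be smooth and projective, and let $V$ be a connection on a dense open $Y^\circ\subset Y$. If $p\ge2$, or if $Y^\circ=Y$, then $\langle w_p(V),\cdot\rangle$ factors through $CH_0(Y)$.
\end{lem}

\begin{proof}
By the moving lemma (\cite{Le}, part I, chapter II, \S3.5), $CH_0(Y)$ is the group of zero-cycles on $Y^\circ$ modulo cycles $\pi_*\operatorname{div}(g)$. Here $\pi:C\to Y$ is a map from a smooth projective curve whose image meets $Y^\circ$, and $g$ is a rational function which is invertible at the points over $Y-Y^\circ$.

Apply the residue theorem on $C$ to $d\log g\wedge w_p(\pi^*V)$. The points over $Y^\circ$ contribute $\langle w_p(V),\pi_*\operatorname{div}(g)\rangle$. The other points contribute $0$, by \eqref{LT} for $C$, lemma \ref{classes}(ii), and lemma \ref{tame}.
\end{proof}

Choose smooth projective compactifications $Y_a$ of the $Y_a^\circ$ such that $\pi_a$ extends to $Y_a$ and $\ell_a$ extends to a subbundle of $\pi_a^*\Omega$. We again write $Q_a$ for the quotient. Let $\Psi_a$ be the connection $\Lambda_a/t\Lambda_a$ on $Y_a^\circ$, defined as in lemma \ref{tame}.

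\begin{thm}\label{chern}
Let $E$ be good on $(X,D)$.
\begin{enumerate}
\item[(i)] For $p\ge2$,
$$(-1)^nw_p(H^*_{DR}(U,E))=\langle w_p(E),c_n(\Omega)\rangle+\sum_am_a\langle w_p(\Psi_a),c_{n-1}(Q_a)\rangle .$$
\item[(ii)] If $V$ is a connection without poles on $X$, then
\begin{multline*}
w_1(H^*_{DR}(U,E\otimes V))-\rk V\cdot w_1(H^*_{DR}(U,E))\\
=(-1)^n\Big\langle w_1(V),\ r\,c_n(\Omega)+\sum_am_ar_a\,\pi_{a*}c_{n-1}(Q_a)\Big\rangle .
\end{multline*}
\end{enumerate}
\end{thm}

For regular singularities there are no $Y_a$, and (i) is the formula of \cite{RR} for flat bundles. Statement (ii) is a de Rham counterpart of the $\ell$-adic twist formula of \cite{UYZ}.

\begin{proof}
Use proposition \ref{exist}. For general $H_i$, the set $X_I\cap D^\circ$ is dense in $X_I\cap D$, and $Y_{a,I}=\pi_a^{-1}(X_I)$ is smooth of codimension $|I|$ and meets $Y_a^\circ$ densely. For the decomposition \eqref{LT} on $X_I$ we take, along $D$, the restriction of the one on $X$. Along the $H_i$ there are no exponential factors.

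Since $\Ch(M)$ is closed, every fibre of $\ell_a$ over $Y_a$ is a polar line, and so has nonzero residue along some $D_i$. Hence $\ell_a$ remains a subbundle of $\pi_a^*\Omega_I$ on all of $Y_{a,I}$. By conditions (b) and (c), the zero scheme of $\nu_I$ in $\pi_a^*\Omega_I/\ell_a$ is exactly $Z_a(\nu_I)$. So $Z(\nu_I)$ and $Z_a(\nu_I)$ represent the top Chern classes of $\Omega_I$ and of $\pi_a^*\Omega_I/\ell_a$.

The residue sequences show that the total Chern class of $\Omega_I$ is the restriction of $c(\Omega)\prod_{i=1}^N(1-H_i)^{-1}$. Since $\sum_I(-1)^{|I|}[X_I]=\prod(1-H_i)$, we find
\begin{equation}\label{cycles}
\sum_I(-1)^{|I|}Z(\nu_I)=c_n(\Omega),\qquad\sum_I(-1)^{|I|}Z_a(\nu_I)=c_{n-1}(Q_a)
\end{equation}
in $CH_0(X)$ and $CH_0(Y_a)$ respectively.

Now apply theorem \ref{main} on each stratum and add. As $g_y$ has order $-m_a$, lemma \ref{tame} gives, for $p\ge2$,
$$-\res(d\log g_y\wedge w_p(E_y))=m_a\langle w_p(\Psi_a),y\rangle .$$
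With \eqref{cycles} and lemma \ref{chow}, this proves (i).

For (ii), use the same $\phi_a$ and $\nu_I$ for $E\otimes V$ as for $E$. In the difference the torsion terms cancel. A point $x$ contributes $r\langle w_1(V),x\rangle$, and a point $y$ contributes
$$-r_a\res\big(d\log g_y\wedge w_1(V|_{\gamma_y})\big)=m_ar_a\langle w_1(V),\pi_{a*}y\rangle .$$
Again \eqref{cycles} and lemma \ref{chow} conclude the proof.
\end{proof}

\section{Two Examples}

We compare \eqref{formula} with two determinants which can be found by the K\"unneth formula.

The rank $2$ Kloosterman connection of \cite{BE}, \S4, depends on $a,b\in K^\times$ and $\alpha,\beta\in k$. It is not admissible, and for this reason it was treated there only up to $2$-torsion. Multiply the first basis vector used there by $a$, and take the coordinate $z=abv$ on $\mathbb G_m$. The matrix becomes
$$\begin{pmatrix}\beta&1\\z&\alpha\end{pmatrix}\frac{dz}z+\omega_0,\qquad\omega_0=-\alpha\,d\log a-\beta\,d\log b .$$
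The form $\nu=dz/z$ is transverse and has no zeros. The point $0$ is regular singular. Over $\infty$ there is a single point $y$, with $z=t^{-2}$, $\phi=2/t$ and $m=r_y=1$. So $g_y=1/t$ and $q_y=1$. Apart from $\omega_0$ the connection is defined over $k$, whence $w_1(E_y)=d\phi+c\,dt/t+\omega_0$ with $c\in k$. Theorem \ref{main} gives
$$-w_1(H^*_{DR})=\res\Big(\frac{dt}t\wedge w_1(E_y)\Big)=-\alpha\,d\log a-\beta\,d\log b .$$
This agrees exactly with the K\"unneth computation in \cite{BE}.

The second example tests the torsion term in dimension $n$. Let $U'$ have dimension $n-1$, with a form $\nu'$ which is transverse for the trivial connection. On $U=\mathbb G_m\times U'$ take $\nabla=d+d(az^m)$ and $\nu=dz/z+\nu'$. Then $Z(\nu)$ is empty, and the points $y$ correspond to the points $x'\in Z(\nu')$. Since $g_y=m\phi$, the residue terms vanish. One finds $b(0)=a$ and $h_y=(-ma)^{n-1}h_{x'}$, so that
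$$q_y=a^{(m-1)[K(x'):K]}\,q_{x'}^m$$
up to squares. The degree of $Z(\nu')$ is $\pm\chi(U')$. Theorem \ref{main}, applied to $U$ and to $U'$, therefore gives
$$w_1(H^*_{DR}(U,E))=\frac{(m-1)\chi(U')}2\,d\log a+m\,w_1(H^*_{DR}(U')).$$
This too is the K\"unneth value, since the cohomology of the first factor has the basis $z^i\,dz/z$, $0\le i<m$, with connection forms $-\frac im\,d\log a$.

\begin{thebibliography}{99}

\bibitem{An} Y. Andr\'e, Structure des connexions m\'eromorphes formelles de plusieurs variables et semi-continuit\'e de l'irr\'egularit\'e, Invent. Math. 170 (2007).

\bibitem{Be} A. Beilinson, $\varepsilon$-factors for the period determinants of curves, arXiv:0903.2674.

\bibitem{BBE} A. Beilinson, S. Bloch, H. Esnault, $\varepsilon$-factors for Gau\ss-Manin determinants, Mosc. Math. J. 2 (2002).

\bibitem{RR} S. Bloch, H. Esnault, A Riemann-Roch theorem for flat bundles, with values in the algebraic Chern-Simons theory, Ann. of Math. 151 (2000).

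\bibitem{BE1} S. Bloch, H. Esnault, Gau\ss-Manin determinants for rank 1 irregular connections on curves, Math. Ann. 321 (2001).

\bibitem{BE} S. Bloch, H. Esnault, Gau\ss-Manin determinant connections and periods for irregular connections, GAFA 2000 (Tel Aviv, 1999); arXiv:math/9912095.

\bibitem{BE2} S. Bloch, H. Esnault, A formula for Gau\ss-Manin determinants, arXiv:math/0004079.

\bibitem{Es} H. Esnault, Characteristic classes of flat bundles and determinant of the Gauss-Manin connection, Proc. ICM 2002; arXiv:math/0206139.

\bibitem{ES} H. Esnault, C. Sabbah, Good lattices of algebraic connections, arXiv:1812.06278.

\bibitem{GL} R. Garc\'ia L\'opez, On the Mellin transform of a $\mathcal D$-module, arXiv:1804.09776.

\bibitem{Gr} M. Groechenig, Higher de Rham epsilon factors, arXiv:1807.03190.

\bibitem{K2} K. Kedlaya, Good formal structures for flat meromorphic connections, II: Excellent schemes, J. Amer. Math. Soc. 24 (2011).

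\bibitem{K3} K. Kedlaya, Good formal structures for flat meromorphic connections, III: Irregularity and turning loci, arXiv:1308.5259.

\bibitem{La} G. Laumon, Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil, Publ. Math. IHES 65 (1987).

\bibitem{Le} M. Levine, Mixed Motives, Math. Surveys and Monographs 57, Amer. Math. Soc., 1998.

\bibitem{LS} F. Loeser, C. Sabbah, \'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes, Comment. Math. Helv. 66 (1991).

\bibitem{Ma} B. Malgrange, Connexions m\'eromorphes, II: le r\'eseau canonique, Invent. Math. 124 (1996).

\bibitem{Mo} T. Mochizuki, Wild harmonic bundles and wild pure twistor $D$-modules, Ast\'erisque 340 (2011).

\bibitem{Pa} D. Patel, De Rham $\varepsilon$-factors, Invent. Math. 190 (2012).

\bibitem{ST} T. Saito, T. Terasoma, Determinant of period integrals, J. Amer. Math. Soc. 10 (1997).

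\bibitem{Ta} D. Takeuchi, Characteristic epsilon cycles of $\ell$-adic sheaves on varieties, arXiv:1911.02269.

\bibitem{UYZ} N. Umezaki, E. Yang, Y. Zhao, Characteristic class and the $\varepsilon$-factor of an \'etale sheaf, arXiv:1701.02841.

\bibitem{WZ} L. Wu, P. Zhou, Log $\mathcal D$-modules and index theorems, arXiv:1904.09276.

\bibitem{X} L. Xiao, Cleanliness and log-characteristic cycles for vector bundles with flat connections, arXiv:1104.1224.

\end{thebibliography}

\end{document}
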